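\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\X}{\mathbb X}
\newcommand{\Y}{\mathbb Y}
\newcommand{\G}{\mathbb G}
\newcommand{\K}{\mathbb K}
\newcommand{\tG}{\widetilde{\mathbb G}}
\newcommand{\tK}{\widetilde{\mathbb K}}
\newcommand{\E}{\mathscr E}
\newcommand{\W}{\mathscr W}
\newcommand{\Ha}{\mathscr H_2^\alpha}
\newcommand{\Hb}{\overline{\mathscr H}{}_2^\alpha}
\newcommand{\Da}{\mathfrak D^\alpha}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}

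\begin{document}

\title[Least energy between arbitrary domains]{Mappings of Least Dirichlet Energy\\ between Arbitrary Planar Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We minimize the Dirichlet energy among strong Sobolev limits of homeomorphisms between two bounded planar domains. The domains may be infinitely connected, and their boundaries are arbitrary. Every homotopy class of finite energy contains a minimizer, and the following criterion, due to Iwaniec and Onninen for doubly connected domains, holds in general:
\begin{center}\emph{A mapping has least energy in its homotopy class exactly when\\ its Hopf differential is holomorphic and real along the boundary.}\end{center}
Two minimizers differ by a conformal change of variables defined off their cracks. This change of variables need not extend across the cracks. In fact, uniqueness up to conformal automorphisms fails already for triply connected Lipschitz domains.
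\end{abstract}

\maketitle

\section{Introduction}

Let $\X$ and $\Y$ be bounded domains in $\C$. We minimize the Dirichlet energy
\[
\E[h]=\iint_\X|Dh|^2=2\iint_\X\big(|h_z|^2+|h_{\bar z}|^2\big)
\]
among homeomorphisms of $\X$ onto $\Y$, with no prescribed boundary values. Injectivity can be lost in the limit: a minimizer may squeeze parts of $\X$, called \emph{cracks}, into $\partial\Y$. Iwaniec and Onninen \cite[Theorems 1.1, 1.3, 1.4]{IO} proved three facts about minimizers among strong limits of homeomorphisms. They exist if the domains are finitely connected without punctures and $\Y$ is Lipschitz. If $\X$ is a ring domain of finite modulus, they are characterized by their Hopf differential $\varphi_h=h_z\overline{h_{\bar z}}\,\dd z^2$. If both hypotheses hold, they are unique up to a conformal automorphism of $\X$. We determine what becomes of these three facts for arbitrary domains.

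Fix a homotopy class $\alpha$ of orientation preserving homeomorphisms of $\X$ onto $\Y$. Let $\Ha$ be the set of its members in $\W^{1,2}(\X)$, and $\Hb$ the strong closure of this set. We always assume that $\Ha\neq\emptyset$. We also leave out the case in which $\X$ is conformally a disk or a punctured disk, where the Riemann mapping theorem solves the problem. Nothing else is assumed about $\X$ or $\Y$. A map $h\in\Hb$ is \emph{energy-minimal} if its energy equals
\[
\mathsf E(\alpha)=\inf\{\E[H]\colon H\in\Ha\}.
\]

\begin{theorem}[Existence]\label{exist}
The class $\Hb$ contains an energy-minimal map.
\end{theorem}

Our main result recognizes these maps. The boundary condition in it is made precise in Definition~\ref{real}.

\begin{theorem}[Hopf criterion]\label{main}
Let $h\in\Hb$ or, more generally, let $h$ be a weak $\W^{1,2}$-limit of maps in $\Ha$. Then $h$ is energy-minimal if and only if $\varphi_h$ is holomorphic in $\X$ and real along $\partial\X$.
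\end{theorem}

In \cite{IO} only the correspondence between boundary components is prescribed. The next statement shows exactly when that suffices.

\begin{corollary}\label{cor}
Let $\X$ and $\Y$ be $n$-connected, $2\le n<\infty$. Consider the strong limits of all orientation preserving $\W^{1,2}$-homeomorphisms with the same boundary correspondence as $\alpha$. The least energy among them is attained. The criterion of Theorem~\ref{main} characterizes the maps that attain it if $n\le3$, and never does if $n\ge4$.
\end{corollary}

Uniqueness survives in the following form.

\begin{theorem}[Uniqueness]\label{uniq}
Any two energy-minimal maps $h,H\in\Hb$ have the same Hopf differential $\varphi$. There is a conformal map $f$ of $H^{-1}(\Y)$ onto $h^{-1}(\Y)$ such that $H=h\circ f$ and $f^*\varphi=\varphi$. If $\X$ is doubly connected, or if $H$ is a homeomorphism onto $\Y$, then $f$ extends to a conformal automorphism of $\X$, and $H=h\circ f$ throughout $\X$.
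\end{theorem}

In general $f$ does not extend, so the uniqueness theorem of \cite{IO} is false one step beyond ring domains.

\begin{theorem}[Nonuniqueness]\label{nonuniq}
There are triply connected Lipschitz domains $\X$ and $\Y$ with a continuum of energy-minimal maps in one homotopy class, no two of which differ by a conformal automorphism of $\X$.
\end{theorem}

The proofs also extend the description of cracks in \cite{IO}. Cracks consist of vertical arcs of $\varphi_h$, and from each of their points exactly one path runs within them to the boundary (Lemmas~\ref{rays} and~\ref{noline}).

The closest earlier work, besides \cite{IO}, concerns ring domains \cite{IKKO,Ka} or the Dirichlet problem for simply connected Lipschitz targets \cite{IOh,KKO}. We borrow several ideas. Our class of deformations is modelled on that of \cite{IKKO}. We show that its least energy is $\mathsf E(\alpha)$; for ring domains this decides a point left open in \cite[\S2]{IKKO}. Interior regularity is quoted from \cite{CIKO,IKO}. The first step of Lemma~\ref{rays} is a version of \cite[Proposition 5.1]{CIKO}, and the use of quasiregular differences in Lemma~\ref{bcont} comes from \cite{IKO}. Identity \eqref{identity} is a form of \cite[Lemma 8.1]{IO}. Proposition~\ref{height} is a length-area inequality in the tradition of Reich, Marden and Strebel \cite{RS,MS}; see \cite[Theorem 3.2]{SS} for the corresponding Dirichlet principle on arbitrary Riemann surfaces. Here it has to be proved with a free boundary, and for maps that omit the cracks. The sliding in Theorem~\ref{nonuniq} resembles that of slit mappings in \cite{FB}.

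\section{Notation and Preliminaries}

\subsection{The boundary of $\X$}
Write $\X=\D/\Gamma$, where $\D$ is the unit disk and $\Gamma$ is a Fuchsian group with limit set $\Lambda$. Functions and differentials keep their names when lifted to $\D$. Either $\X$ is an annulus and $\Gamma$ has one hyperbolic generator, or $\Gamma$ is nonelementary. In the second case $\Lambda$ is perfect, and the pairs of fixed points of hyperbolic elements are dense in $\Lambda\times\Lambda$. The components of $\partial\D\setminus\Lambda$ are called \emph{gaps}.

\begin{definition}\label{real}
An integrable holomorphic quadratic differential on $\X$ is \emph{real along $\partial\X$} if its lift extends holomorphically across each gap and is real on it.
\end{definition}

For finitely connected domains without punctures this is the definition of \cite{IO}. By reflection, the lift is holomorphic in the simply connected domain $\Omega_I=(\widehat\C\setminus\partial\D)\cup I$, for every gap $I$.

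\subsection{Deformations}
\begin{definition}
The class $\Da$ consists of the maps $h\in\W^{1,2}(\X)$ with $J_h\ge0$ and $\iint_\X J_h\le|\Y|$ for which there are homeomorphisms $h_j\in\alpha$ such that
\begin{enumerate}[(a)]
\item $h_j\to h$ locally uniformly;
\item for each compact $L\subset\Y$, the sets $h_j^{-1}(L)$ lie in one compact subset of $\X$.
\end{enumerate}
We call $h\in\Da$ a \emph{Hopf solution} if $\varphi_h$ is holomorphic and real along $\partial\X$.
\end{definition}

Clearly $\Ha\subset\Da$. We identify the covering group of $\Y$ with $\Gamma$ by means of $\alpha$, so that each $h_j^{-1}$ has a $\Gamma$-equivariant lift $F_j\colon\widetilde\Y\to\D$.

\begin{lemma}\label{compact}
Every sequence in $\Da$ of bounded energy has a subsequence that converges, weakly and locally uniformly, to a map in $\Da$.
\end{lemma}

\begin{proof}
Let $h\in\Da$ with $\E[h]\le M$, and let $B=B(y,4r)\Subset\Y$. Take a $1/r$-Lipschitz function $\chi$ that equals $1$ on $[0,2r]$ and $0$ on $[3r,\infty)$. For large $j$, the function $\chi(|h-y|)$ has compact support in the Jordan domain $h_j^{-1}(B)$ and equals $1$ on the continuum $h_j^{-1}(\overline{B(y,r)})$. Its Dirichlet integral is at most $M/r^2$. By Gr\"otzsch's theorem, a lift of this continuum has hyperbolic diameter bounded in terms of $M/r^2$. Chaining disks, we obtain for every continuum $L\subset\widetilde\Y$
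\begin{equation}\label{diam}
\operatorname{diam}_{\rm hyp}F_j(L)\le C(L,M)\qquad\text{for all large }j.
\end{equation}
Thus each $\gamma\in\Gamma$ moves $F_j(y)$ by a bounded amount. If $\Gamma$ is nonelementary, two noncommuting hyperbolic elements confine $F_j(y)$ to a compact subset of $\D$. If $\Gamma$ is cyclic, the generator confines it to a compact set modulo $\Gamma$. So, for large $j$, the compact set in (b) can be chosen to depend only on $L$ and $M$.

Locally uniform limits of homeomorphisms with bounded energy are locally equicontinuous, by the Courant--Lebesgue lemma. A diagonal choice of approximating homeomorphisms now gives (a) and (b) for the limit. The conditions on the Jacobian persist because Jacobians converge as distributions.
\end{proof}

In particular, $\Da$ contains all weak limits of maps in $\Ha$.

\subsection{Inner variation}
\begin{lemma}\label{inner}
The least energy in $\Da$ is attained, and only by Hopf solutions.
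\end{lemma}

\begin{proof}
Existence follows from Lemma~\ref{compact}. Let $\lambda$ be a smooth vector field which either has compact support in $\X$, or is supported in a small half-disk of $\overline\D$ centered on a gap and is tangent to the gap. Its flow gives quasiconformal diffeomorphisms of $\X$ isotopic to the identity, and composition with these preserves $\Da$. Hence a minimizer satisfies $\re\iint h_z\overline{h_{\bar z}}\,\lambda_{\bar z}=0$. By Weyl's lemma, $\varphi_h$ is holomorphic, and so is its reflection across each gap; see \cite[\S3]{IO}.
\end{proof}

\subsection{Trajectories}\label{traj}
Let $\varphi\not\equiv0$ be holomorphic and integrable on $\X$. Away from its zeros we use natural parameters $z=x+iy$, in which $\varphi=\dd z^2$. Lengths, rectangles and the area $\dd A=\dd x\,\dd y$ refer to these parameters. Note that $A(\X)<\infty$. A trajectory is \emph{regular} if it does not end at a zero; all but countably many are regular. A \emph{vertical path} is a locally injective path made of vertical arcs and zeros.

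We use the following standard facts about a simply connected domain, such as $\D$ or $\Omega_I$ \cite[\S\S14--16]{St}. A regular trajectory is a properly embedded line. A vertical path is injective and meets each horizontal trajectory at most once. The points joined to $p$ by vertical paths form a closed, locally finite tree $T_p$.

Let $d(p,q)$ be the infimum of $\int|\dd x|$ over curves from $p$ to $q$ in $\D$. If a curve meets the vertical trajectories through a subset of length $L$ of one horizontal trajectory, then $\int|\dd x|\ge L$ along it. In particular, $d$ restricts to arc length on a horizontal trajectory.

Motion at unit speed along either family of trajectories preserves area on the orientation double cover of $\X\setminus\{\varphi=0\}$. Consider the points with infinite future whose past has length in $[n,n+1)$. These sets are disjoint and have equal areas for $n=0,1,\dots$, so they are null. By Poincar\'e's recurrence theorem, almost every trajectory in $\D$ is therefore of one of two types. It is \emph{finite}, that is, of finite length, or it is \emph{recurrent}: it is infinite in both directions, and both halves of its projection return arbitrarily close to the initial point with the initial direction.

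\emph{Almost every finite trajectory has two endpoints on $\partial\D$, and those ending at a given point $\xi$ form a null set.} Indeed, consider the trajectories of length at most $n$ that cross a fixed transversal arc. They are disjoint and sweep out a finite $A$-area. By the Cauchy--Schwarz inequality, every $\varrho\in L^2(\D)$ is integrable along almost all of them with respect to Euclidean length. Take $\varrho=1$, and then $\varrho=1/(r\log(4/r))$, where $r$ is the Euclidean distance to $\xi$.

\section{Cracks}

In this and the next two sections $h$ is a Hopf solution and $\varphi=\varphi_h$. Put $\G=h^{-1}(\Y)$ and $\K=\X\setminus\G$, and let $\tG$, $\tK$ be their preimages in $\D$. We quote two regularity theorems.
\begin{itemize}
\item A $\W^{1,2}$-map with nonnegative Jacobian and bounded, H\"older continuous Hopf product is locally Lipschitz \cite[Theorem 1.3]{IKO}. This applies locally to $h$.
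\item A proper monotone $\W^{1,2}$-map of one bounded simply connected domain onto another, with holomorphic Hopf differential, is a harmonic diffeomorphism \cite[Corollary 1.13]{CIKO}.
\end{itemize}

\begin{lemma}\label{basic}
\begin{enumerate}[\rm(i)]
\item $h$ is a harmonic diffeomorphism of $\G$ onto $\Y$, and $J_h=0$ almost everywhere on $\K$.
\item $\tG$ is connected. For $H\in\Ha$, the map $g=h^{-1}\circ H$ lifts to an orientation preserving homeomorphism of $\D$ onto $\tG$ that commutes with $\Gamma$.
\item If $p\in\tK$ is interior to a closed disk $B\subset\D$, then $h$ is constant on a continuum joining $p$ to $\partial B$.
\end{enumerate}
\end{lemma}

\begin{proof}
For disks $B_1\Subset B_2\Subset B_3\Subset\Y$ and large $j$ we have
\[
h^{-1}(\overline{B_1})\subset h_j^{-1}(B_2)\subset h^{-1}(B_3).
\]
So the preimage of a disk $B\Subset\Y$ is an increasing union of Jordan domains, and each fiber over $B$ is a decreasing intersection of closed Jordan domains. Thus $h\colon h^{-1}(B)\to B$ is proper, monotone and onto, hence a harmonic diffeomorphism. Now (i) follows, since $\iint_\G J_h=|\Y|$.

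The maps $h_j^{-1}$ converge locally uniformly to $h^{-1}\colon\Y\to\G$. By the proof of Lemma~\ref{compact}, a subsequence of their equivariant lifts converges to an equivariant lift of $h^{-1}$; in the cyclic case we first compose them with powers of the generator. This gives (ii).

If (iii) fails, there are an open set $U$, with $p\in U\Subset B$, and $\eps>0$ such that $|h-h(p)|>2\eps$ on $\partial U$. The maps $h_j$ are open, so $h_j(U)$ contains $h(p)$ for large $j$. But $h(p)\notin\Y$.
\end{proof}

If $\varphi\equiv0$, then $J_h\ge0$ forces $h_{\bar z}=0$. By (iii), $\K$ is empty, so $h$ is a conformal map in $\Ha$. Its energy $2|\Y|$ is the least possible, and any other minimizer is conformal too. From now on we assume that $\varphi\not\equiv0$.

In natural parameters put $a=|h_x|$ and $b=|h_y|$. The equation $h_z\overline{h_{\bar z}}=1$ says that
\begin{equation}\label{ab}
h_x\perp h_y,\qquad a^2=4+b^2,\qquad J_h=ab.
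\end{equation}
Here $b>0$ on $\G$ and $b=0$ almost everywhere on $\K$. We set $b=0$ on all of $\K$. Then
\begin{equation}\label{energy}
\E[h]=4A(\X)+2\iint_\G b^2\,\dd A.
\end{equation}

\begin{lemma}\label{rays}
Every $p\in\tK$ is the origin of a properly embedded ray in $T_p$ on which $h$ is constant. Consequently, each regular vertical trajectory in $\D$ meets $\tG$ in a connected set. Closed vertical trajectories in $\X$ lie in $\G$.
\end{lemma}

\begin{proof}
Let $y_\circ=h(p)$. We first show that, in a rectangle in $\X$, almost every vertical segment misses the fiber $h^{-1}(y_\circ)$. The fiber has zero area because $a\ge2$. So if the claim fails, there are $r_\circ>0$ and a set of segments of measure $\mu>0$ on each of which $|h-y_\circ|$ takes all values in $[0,r_\circ]$. For every $r<r_\circ$ we then get
\[
2\mu r\le\iint_{|h-y_\circ|<r}2b\,\dd A\le\iint_{|h-y_\circ|<r}J_h\le\pi r^2,
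\]
which is absurd.

Let $L$ be a continuum from Lemma~\ref{basic}(iii). Choose a compact subtree of $T_p$ that contains $L\cap T_p$ and whose endpoints are regular points outside $L$. It has arbitrarily thin neighborhoods bounded by vertical arcs that miss the fiber and by short horizontal arcs through its endpoints. These boundaries miss $L$, so $L\subset T_p$. As the disk $B$ is arbitrary and $T_p$ is locally finite, we obtain the ray.

If a closed vertical trajectory $c$ meets $\K$, it follows that $h$ is constant on $c$. The diameter of the Jordan curve $h_j(c)$ then tends to zero, and $h_j$ maps one component of $\X\setminus c$ inside this curve. So $h$ is constant on an open set, contrary to $a\ge2$.
\end{proof}

\begin{lemma}\label{bcont}
Away from the zeros of $\varphi$, the function $\omega$ defined by $b=2\sinh\omega$ is continuous and subharmonic. In particular, $b$ is continuous and belongs to $\W^{1,2}_{\rm loc}$ there.
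\end{lemma}

\begin{proof}
In a natural parameter let $k=h_z$. Then $h_{\bar z}=1/\bar k$ and $|k|\ge1$ almost everywhere. On $\G$ the function $\omega=\log|k|$ is positive and harmonic. It suffices to show that it tends to $0$ at each $z_\circ\in\K\cap\partial\G$.

Suppose that $M=\limsup_{\G\ni z\to z_\circ}|k|>1$. Choose $z_n\to z_\circ$ in $\G$ with $k(z_n)\to k_\circ$ and $|k_\circ|=M$, and let $r_n=\operatorname{dist}(z_n,\K)$. A subsequence of the uniformly Lipschitz maps
\[
f_n(z)=r_n^{-1}\big[h(z_n+r_nz)-h(z_n)\big]
\]
converges locally uniformly in $\C$ to a map $f$. In the unit disk $f_z$ is holomorphic and its modulus is greatest at $0$. So there $f$ equals the injective linear map $L(z)=k_\circ z+\bar z/\overline{k_\circ}$.

Since $|1/\bar k-1/\overline{k_\circ}|\le|k-k_\circ|/M$, the maps $f_n-L$ are quasiregular with a common bound on the distortion. Hence $f-L$ is quasiregular. It vanishes on a disk, so it vanishes identically. But Lemma~\ref{rays}, applied at the point of $\K$ nearest to $z_n$, shows that $f$ is constant on a vertical ray. This is a contradiction.
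\end{proof}

\section{Hopf solutions minimize the energy}

\subsection{An integral identity}
Let $H\in\Ha$ and $g=h^{-1}\circ H$. Write $g=u+iv$, using natural parameters at both ends. The quantities $|u_x|$, $|u_y|$ and $|g_{\bar z}|$ do not depend on their choice. By \eqref{ab},
\[
|DH|^2=a(g)^2|\nabla u|^2+b(g)^2|\nabla v|^2=4|\nabla u|^2+2b(g)^2J_g+4b(g)^2|g_{\bar z}|^2 .
\]
We integrate, change variables in the middle term, and subtract \eqref{energy}:
\begin{equation}\label{identity}
\begin{split}
\E[H]-\E[h]={}&4\iint_\X\Big[(|u_x|-1)^2+u_y^2+b(g)^2|g_{\bar z}|^2\Big]\dd A\\
&+8\iint_\X\big(|u_x|-1\big)\,\dd A.
\end{split}
\end{equation}
We shall prove that the last integral is nonnegative.

\subsection{Ends of trajectories}
Say that $\xi\in\partial\D$ is \emph{screened} from a line $\ell\subset\D$ if $\xi$ is interior to a closed arc of $\partial\D$ that misses the closure $\overline\ell$ and whose endpoints are the fixed points of a hyperbolic element of $\Gamma$. The next lemma is where the boundary condition enters.

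\begin{lemma}\label{ends}
For almost every $p\in\D$ whose horizontal trajectory $m$ is finite, the following holds. Let $\ell$ be the vertical trajectory through $p$, and let $\xi$ be an endpoint of $m$. Then either $\xi$ is screened from $\ell$, or $\xi$ lies in a gap $I$ and some nontrivial $\gamma\in\Gamma$ preserves both $I$ and $\ell$.
\end{lemma}

\begin{proof}
By \S\ref{traj} we may assume the following. Both $\ell$ and $m$ are regular in every $\Omega_I$ as well as in $\D$. The trajectory $\ell$ is finite or recurrent. No endpoint of $m$, or of $\ell$ when it is finite, is an endpoint of a gap. Finally, $p$ is a density point, along $\ell$, of the points with finite horizontal trajectories.

We use the following remark twice. Two horizontal rays that leave $\ell$ on the same side, together with the segment of $\ell$ between them, cut off from $\D$ a region that misses $\ell$. This is because the rays do not meet $\ell$ again.

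\textbf{Case 1: $\xi\in\Lambda$.} On both sides of $p$ there are points of $\ell$ whose horizontal rays, on the side of $\xi$, end at points other than $\xi$. By the remark, $\xi\notin\overline\ell$. Since $\Lambda$ accumulates at $\xi$ from both sides, $\xi$ is screened.

\textbf{Case 2: $\xi$ lies in a gap $I$.} Reflection in the unit circle preserves every trajectory in $\Omega_I$ that meets $I$, in particular the extension of $m$. Let $\ell'$ be a vertical trajectory that crosses $m$ and is regular in $\Omega_I$. If it met $I$, it would cross the extension of $m$ again at the mirror point, which is impossible. So $\ell'$ does not accumulate on $I$. This applies to $\ell$. It also shows that
\begin{equation}\label{toI}
d(q,I)=\text{the length of $m$ from $q$ to $\xi$},\qquad q\in m.
\end{equation}

If $\overline\ell$ misses the endpoints of $I$, then $\xi$ is screened: use $\overline I$ itself when $\Gamma$ is cyclic, and a slightly larger arc otherwise. This covers the case of finite $\ell$.

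Let $\ell$ be recurrent. There are points $p_+$, $p_-$ on its two halves and elements $\gamma_\pm\in\Gamma$ such that $\gamma_\pm m$ crosses $\ell$ at $p_\pm$, with $\gamma_\pm\xi$ reached on the same side as $\xi$. Suppose that one of them, say $\gamma_+$, preserves $I$. The function $d(\cdot,I)$ is constant on $\ell$ and invariant under $\gamma_+$, so \eqref{toI} gives $\gamma_+^{-1}p_+=p$. Thus $\gamma_+\ell=\ell$, which is the second alternative.

Otherwise neither of the points $\gamma_\pm\xi$ lies in $\overline I$. The remark gives two regions that miss $\ell$, one on each side of the ray from $p$ to $\xi$. Their arcs on $\partial\D$ run from $\xi$ to $\gamma_\pm\xi$ in opposite directions, and so contain the two endpoints of $I$ in their interiors. Hence $\xi$ is screened.
\end{proof}

\begin{lemma}\label{cross}
For $p$, $\ell$ and $m$ as in Lemma~\ref{ends}, the curve $g(m)$ meets $\ell$.
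\end{lemma}

\begin{proof}
The two tails of $m$ lie on opposite sides of $\ell$. We show that $g$ keeps the tail at each endpoint $\xi$ on its own side.

In the second alternative, $\ell$ covers a closed trajectory, so $\ell\subset\tG$ by Lemma~\ref{rays}. The $\gamma$-invariant lines $\ell$ and $g^{-1}(\ell)$ both join the endpoints of $I$. The tail of $m$ lies on the side facing $I$ of each of them. The claim follows because $g$ preserves orientation and commutes with $\gamma$.

Now let $\xi$ be screened by an arc $\sigma$, belonging to $\gamma\in\Gamma$. All points of $\D$ near $\sigma$ lie on one side of $\ell$. Let $P$ be the closed hyperbolic half-plane between $\sigma$ and the axis of $\gamma$. The image $c$ of the axis under $g$ is a $\gamma$-invariant line in $\tG$ with the same endpoints. As before, $g(P)$ lies in the closed region $P'$ between $c$ and $\sigma$.

The set $\ell\cap P'$ is compact. If it is nonempty, its first and last points along $\ell$ lie on $c\subset\tG$. By Lemma~\ref{rays}, the whole segment between them lies in $\tG$. So in either case $P\cap g^{-1}(\ell)$ is compact. Remove from $P$ a large hyperbolic disk centered on the axis. What remains is connected and contains the tail of $m$. Its image misses $\ell$ and contains the tails of $c$, which approach $\sigma$. This proves the claim.
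\end{proof}

\begin{proposition}\label{height}
We have $\iint_\X|u_x|\,\dd A\ge A(\X)$. Consequently $\E[h]\le\mathsf E(\alpha)$.
\end{proposition}

\begin{proof}
The map $g$ is locally absolutely continuous on almost every horizontal trajectory $m$. If $m$ is finite, Lemma~\ref{cross} and Fubini's theorem show that, for almost every such $m$, the curve $g(m)$ meets almost every vertical trajectory crossing $m$. So $\int_m|u_x|\,\dd x$ is at least the length of $m$. Averaging along trajectories gives the inequality on the part of $\X$ swept out by the finite ones.

Let $\X'$ be the part swept out by the recurrent trajectories. The function $\Delta(p)=d(p,g(p))$ is finite and descends to $\X$. If $p_t$ is the point at distance $t$ from $p$ along $m$, then
\[
\int_0^L|u_x|(p_t)\,\dd t\ge d\big(g(p),g(p_L)\big)\ge L-\min\{L,\Delta(p)\}-\min\{L,\Delta(p_L)\}.
\]
Integrate over both directions and all $p\in\X'$. Since the motion preserves area,
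\[
\iint_{\X'}|u_x|\,\dd A\ge A(\X')-2\iint_{\X'}\min\{1,\Delta/L\}\,\dd A.
\]
The last term tends to zero as $L\to\infty$. The second assertion follows from \eqref{identity}.
\end{proof}

\section{Opening the cracks, proof of Theorems \ref{exist} and \ref{main}}

We now approximate a Hopf solution by homeomorphisms. No information about $\partial\Y$ is available, so we only change the independent variable.

\subsection{The direction of a crack}
\begin{lemma}\label{noline}
No properly embedded vertical path, infinite in both directions, lies in $\tK$.
\end{lemma}

\begin{proof}
Since $\tG$ is connected, one side $P$ of such a line would miss $\tG$. For almost every $p\in P$, the vertical trajectory $\ell$ through $p$ is regular and lies in $P$. Let $m$ be the horizontal trajectory through $p$. If $m$ is finite, Lemma~\ref{cross} says that $\ell$ meets $g(m)\subset\tG$, which is false. If $m$ is recurrent, follow it from $p$ on the side of $\ell$ away from $\tG$. Then $d(p_t,\tG)\ge t$. But $d(\cdot,\tG)$ is continuous and $\Gamma$-invariant, so it stays bounded at the times of return.
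\end{proof}

Thus exactly one ray in $T_p\cap\tK$ starts at each $p\in\tK$. We call its direction \emph{downstream}. The points whose rays pass through $p$ form a closed subtree that contains no ray, and is therefore compact.

Extend this subtree slightly downstream, and slightly into $\tG$ along all the other vertical arcs that leave it. The result has a thin neighborhood bounded by arcs of regular vertical trajectories, by horizontal caps in $\tG$, and by one horizontal arc downstream of $p$. A ray in $\tK$ can cross the boundary of this neighborhood only through the last arc, and only once. So it can leave the neighborhood but cannot enter it. This has two consequences.
\begin{itemize}
\item The downstream direction is continuous on $\K\setminus\{\varphi=0\}$.
\item The rays that start at zeros of $\varphi$ in $\tK$ form a locally finite family.
\end{itemize}
The components of the union of these rays are trees with one end. No nontrivial element of $\Gamma$ preserves one of them, for it would have an invariant line there. They therefore project to a locally finite family of disjoint, properly embedded, one-ended trees in $\X$. Let $\X_\circ$ be the complement of these trees. For $p\in\K\cap\X_\circ$, the set upstream of $p$ is a vertical segment in $\X_\circ$, possibly a point, and it contains no zero.

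\subsection{Approximation}
\begin{proposition}\label{open}
Every Hopf solution belongs to $\Hb$.
\end{proposition}

\begin{proof}
We say that a property holds for \emph{finely small} functions $\eps$ if it holds whenever the $\mathscr C^1$-norms of $\eps$ on some locally finite family of compact sets are below suitable positive bounds. A series $\sum\lambda_i\eta_i$ of test functions is finely small if the $\lambda_i>0$ decrease fast enough. Fix $\delta>0$.

\textbf{Step 1.} \emph{There is a locally bi-Lipschitz homeomorphism $\Psi$ of $\X$ onto $\X_\circ$, homotopic in $\X$ to the identity, with $|h\circ\Psi-h|<\delta$ and $\E[h\circ\Psi]<\E[h]+\delta$.}

We treat the trees in disjoint neighborhoods, with summable errors. A tree $T$ consists of smooth arcs meeting at nonzero angles. Choose thin closed regular neighborhoods $N\subset N'$ of $T$, the second twice as thick as the first. Each is a topological half-plane. Collapse the cross-sections of $N$ onto $T$ and stretch those of $N'\setminus N$ to compensate, doing the same radially around the vertices. This gives a piecewise $\mathscr C^1$ map $\kappa$ that is the identity outside $N'$, takes $N$ to $T$, and is a locally bi-Lipschitz homeomorphism of $\X\setminus N$ onto $\X\setminus T$. Its local Lipschitz bounds do not grow as $N'$ gets thinner. Since $h$ is locally Lipschitz, $w=h\circ\kappa$ is as close to $h$ as we please, uniformly and in energy.

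On the interior of $N'$ choose piecewise $\mathscr C^1$, locally bi-Lipschitz coordinates $(t,r)\in\R\times(-\infty,1)$ in which $N=\{r\le0\}$. Then $w$ is constant for $r\le0$. Moreover, for almost every $t$, the derivative $w_t$ has essential limit $0$ at $(t,0)$. Indeed, $\kappa_t(t,0)$ either vanishes or is a vertical vector at a regular point of $T$, where $b\to0$ by Lemma~\ref{bcont}.

Take test functions $\eta_i\ge0$ supported in $\{r<\frac12\}$, with $\partial_r\eta_i\ge0$ for $r\le0$, such that the sets $\{\partial_r\eta_i>0\}$ cover $\{r\le0\}$. If $\eps=\sum\lambda_i\eta_i$ is finely small, then
\[
(t,r)\mapsto(t,\,r_++\eps(t,r)),\qquad r_+=\max\{r,0\},
\]
is a locally bi-Lipschitz homeomorphism onto $\{0<r<1\}$. Let $\Psi$ be its composition with $\kappa$. Suppose that $\eps\to0$ in $\mathscr C^1$ on a compact set. On the part where $r<0$, the gradient of $h\circ\Psi$ is at most $|w_t(t,\eps)|+C|\nabla\eps|$, which tends to zero boundedly almost everywhere. On the part where $r>0$, we compose $w$ with maps that tend to the identity in $\mathscr C^1$. So $h\circ\Psi\to w$ uniformly and in $\W^{1,2}$ on the compact set. A finely small $\eps$ therefore has the required properties.

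\textbf{Step 2.} \emph{There is a homeomorphism $\Phi$ of $\X_\circ$ onto $\G$, homotopic in $\X$ to the inclusion, such that $h\circ\Phi$ is as close to $h$ as we please, uniformly and in $\W^{1,2}$, on each member of a given locally finite family of compact subsets of $\X_\circ$.}

The upstream direction extends continuously to a closed neighborhood $V$ of $\K\cap\X_\circ$ in $\X_\circ$ that contains no zeros. On $V$ we use natural parameters in which $y$ increases upstream. Every point of $V$ lies inside a rectangle whose top side is in $\G$ and whose vertical segments meet $\K$ in initial intervals, possibly empty. For points of $\K$ the rectangle can be taken in $V$.

Using such rectangles, choose test functions $\eta_i\ge0$ supported in $V$, each with $\partial_y\eta_i\ge0$ outside a compact subset of $\G$, such that the sets $\{\partial_y\eta_i>0\}$ cover $\K\cap\X_\circ$. Let $\eps=\sum\lambda_i\eta_i$ be finely small, with $\lambda_i\partial_y\eta_i\ge-2^{-i-1}b$ for $i\ge1$. Then $b+\eps_y>0$ on $V$, and $\eps>0$ on $\K\cap\X_\circ$. Put $\Phi(p)=p$ where $\eps(p)=0$. Elsewhere put $\Phi(x,y)=(x,\phi)$, where $\phi>y$ is determined by
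\begin{equation}\label{phi}
\int_y^\phi b(x,s)\,\dd s=\eps(x,y).
\end{equation}
In other words, $h(p)$ is moved by the distance $\eps(p)$ along the image of the vertical trajectory. We have $\Phi(p)\in\G$, and $b$ is smooth and positive near that point. By Lemma~\ref{bcont} and the implicit function theorem, $\phi$ is continuous and in $\W^{1,2}_{\rm loc}$, with
\[
b(\Phi)\phi_y=b+\eps_y,\qquad b(\Phi)\phi_x=\eps_x-\int_y^\phi b_x\,\dd s.
\]
In particular $\phi_y>0$, so $\Phi\colon\X_\circ\to\G$ is a local homeomorphism.

Next, $|h\circ\Phi-h|\le\eps$, and $\eps$ tends to zero outside compact subsets of $\X_\circ$. Since the preimages under $h$ of compact subsets of $\Y$ are compact, $\Phi$ is proper. Hence it is a covering map. Its restriction to $\G$ is homotopic within $\G$ to the identity, through the maps defined by $t\eps$, $0\le t\le1$. So $\Phi$ is surjective on fundamental groups, and is a homeomorphism. Sliding along vertical segments gives the homotopy to the inclusion.

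Finally, by \eqref{ab},
\[
|D(h\circ\Phi)|^2=4+b(\Phi)^2+(b+\eps_y)^2+\Big(\eps_x-\int_y^\phi b_x\,\dd s\Big)^2.
\]
Let $\eps\to0$ in $\mathscr C^1$ on a compact part of a rectangle. Then $\Phi(p)$ tends to $p$ if $p\in\G$, and to the upstream tip of the crack if $p\in\K$. The function $b$ is continuous, and $b_x=0$ almost everywhere on $\K$. So the right side tends to $4+2b^2=|Dh|^2$ almost everywhere. It is dominated by the integrable function $C+C\int b_x^2\,\dd s$, the integral being taken over the whole vertical segment. Uniform convergence together with convergence of the energies gives strong convergence.

\textbf{Step 3.} The homeomorphism $H=h\circ\Phi\circ\Psi$ of $\X$ onto $\Y$ belongs to $\alpha$, by Lemma~\ref{basic}(ii). Since $\Psi$ is locally bi-Lipschitz, Step 2 lets us arrange that $|H-h|<2\delta$ and $\E[H]<\E[h]+2\delta$. As $\delta\to0$, these maps converge strongly to $h$.
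\end{proof}

\begin{proof}[Proof of Theorems \ref{exist} and \ref{main}]
By Propositions~\ref{height} and~\ref{open}, every Hopf solution lies in $\Hb$ and has energy $\mathsf E(\alpha)$. Lemma~\ref{inner} provides a Hopf solution of least energy in $\Da$. This proves Theorem~\ref{exist} and shows that the least energy in $\Da$ is $\mathsf E(\alpha)$. By the same lemma, every energy-minimal map is then a Hopf solution. Since weak limits of maps in $\Ha$ belong to $\Da$, Theorem~\ref{main} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $n\le3$ the boundary correspondence determines the homotopy class. Let $n\ge4$. Composing with Dehn twists, we get infinitely many classes of finite energy with that correspondence.

Only finitely many classes contain a homeomorphism $H$ with $\E[H]\le M$. Indeed, the bound \eqref{diam} does not depend on the class. It shows that $H^{-1}$ carries a fixed finite set of generators of $\pi_1(\Y,y)$ to classes of loops of bounded hyperbolic length. These generate a nonabelian group, so their base point lies in a fixed compact subset of $\X$. This leaves finitely many possibilities.

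Thus the numbers $\mathsf E(\alpha)$ have a smallest member and are unbounded. Each of them is the energy of a strong limit that satisfies the criterion.
\end{proof}

\section{Uniqueness, proof of Theorem \ref{uniq}}

The case $\varphi_h\equiv0$ was settled after Lemma~\ref{basic}, so let $\varphi=\varphi_h\not\equiv0$. Put $\G_H=H^{-1}(\Y)$. By Lemma~\ref{basic}, $f=h^{-1}\circ H$ is a diffeomorphism of $\G_H$ onto $\G$, and it has a lift that commutes with $\Gamma$.

Take $H_n\in\Ha$ converging to $H$ strongly and locally uniformly. Then $h^{-1}\circ H_n\to f$ in $\W^{1,2}_{\rm loc}(\G_H)$. Apply \eqref{identity} to $H_n$, and use Proposition~\ref{height} and Fatou's lemma. For $f=u+iv$ we obtain $f_{\bar z}=0$, $u_y=0$ and $|u_x|=1$. So $f$ is conformal, and $f'=\pm1$ in natural parameters. Hence $\varphi_H=f^*\varphi=\varphi$ on $\G_H$, and $\varphi_H=\varphi$ on $\X$ by analytic continuation.

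Suppose that $\G_H=\X$. The lift of $f$ is a holomorphic self-map of $\D$ that commutes with a hyperbolic element. It cannot shorten the distance between a point of the axis and its translate. By the Schwarz lemma it is an automorphism, so $\G=\X$.

Now let $\X=\{r<|z|<R\}$. Reality on both circles gives $\varphi=c\,\dd z^2/z^2$. Therefore $zf'/f=\pm1$, and the homotopy class forces $f(z)=\lambda z$. Suppose that $|\lambda|\ne1$. Interchanging $h$ and $H$ if necessary, assume $|\lambda|>1$. Extend the function $\omega$ of Lemma~\ref{bcont} by zero outside $\G$. That lemma, applied to $h$ and to $H$, shows that $\omega$ is subharmonic both on $\X$ and on $\lambda\X$. But it is positive on $\G\subset\X\cap\lambda\X$ and has compact support in the annulus $\X\cup\lambda\X$. This contradicts the maximum principle.

So $f$ is a rotation. The maps $H$ and $h\circ f$ agree on $\G_H$ and are constant along the same cracks. Every crack reaches the closure of $\G_H$, so they agree on $\X$. \qed

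\section{How to slide a hole, proof of Theorem \ref{nonuniq}}

We construct a harmonic diffeomorphism of an annulus with a rectangular hole. It will extend, with cracks, to two end portions of the hole. The smaller hole that remains can then be shifted, and shifting it merely rotates the domain.

\subsection{A harmonic map}
We work on the cylinder $\C/2\pi i\mathbb Z$ with coordinate $z=x+iy$. We identify it with $\C\setminus\{0\}$ by $\zeta=e^z$, and complete it to the sphere. Let
\[
R=\{|x|\le\rho\delta,\ |y|\le\delta\}.
\]
We first fix a small $\rho$, then a small $\eps$, and finally let $\delta\to0$.

Let $w$ map the complement of $R$ in the sphere conformally onto $\D$, with $w(i\pi)=0$ and $w(\rho\delta)=1$. Then $w(\bar z)=\overline{w(z)}$ and $w(-z)=-w(z)$. The ends $x=\pm\infty$ go to points $\pm\tau$, where $\tau>0$. As $\delta\to0$, we have $\tau\to0$, and $w\to0$ locally uniformly away from $z=0$. The vertical sides of $R$ correspond to the arcs $\{e^{it}\colon|t|\le t_\delta\}$ and its negative. Their harmonic measure is close to $1$ when $R$ is small and narrow, so we can fix $\rho$ such that $t_\delta>\pi/3$ for all small $\delta$.

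Choose a smooth, even, $\pi$-periodic function $\chi\ge0$ that is positive exactly where $|t|<\pi/3$ modulo $\pi$, and for which $\int_0^{2\pi}\chi\cos2t\,\dd t=0$. Let $S$ be holomorphic in $\D$ and real on the real axis, with
\[
\re S(e^{it})=\eps\chi(t)\,(1+s_1\cos t+s_2\cos2t).
\]
The real numbers $s_1$ and $s_2$ will be chosen shortly. Put
\[
k=e^{S(w)}\,\frac{(w+\tau)(1-\tau w)}{(w-\tau)(1+\tau w)}=\zeta\,e^{S(w)+B(w)}.
\]
The rational factor has the same zero and pole as $\zeta$ and is unimodular on $\partial\D$. So $B$ is holomorphic in $\D$, real on the real axis, and $\re B=-x$ on the boundary. Hence $B\to0$ locally uniformly in $\D$.

We require that $(S+B)'(\pm\tau)=0$. Take the half sum of these two real equations, and their difference divided by $2\tau$. This is a linear system for $s_1,s_2$, which converges to $S'(0)=S''(0)=0$, that is, to
\[
s_1\int\chi\cos^2t\,\dd t=0,\qquad s_2\int\chi\cos^22t\,\dd t=0.
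\]
So it is solvable for small $\delta$, and $s_1,s_2\to0$.

With this choice, the forms $k\,\dd z=e^{S+B}\dd\zeta$ and $\dd z/k=e^{-S-B}\zeta^{-2}\dd\zeta$ have no residues. Therefore
\[
h=\int k\,\dd z+\overline{\int\frac{\dd z}{k}}
\]
is a single-valued harmonic map with $\varphi_h=\dd z^2$. We normalize it by $h(\bar z)=\overline{h(z)}$. Writing $k=e^{\omega+i\theta}$, we have
\begin{equation}\label{dh}
h_x=2e^{i\theta}\cosh\omega,\qquad h_y=2ie^{i\theta}\sinh\omega.
\end{equation}
These derivatives are continuous up to $\partial R$. On $\partial R$ we have $\omega\ge0$, and $\omega$ vanishes on the horizontal sides and near the ends of the vertical sides. Also $|\omega|+|\theta|\le C\eps$ on $\partial R$ for small $\delta$, where $C$ depends only on $\chi$.

\subsection{Injectivity}
Let $2x_\circ$ be the mean value of $\eps\chi$, and put $\G=\{|x|<x_\circ\}\setminus R$. Near the circles $x=\pm x_\circ$, the function $\omega$ converges in $\mathscr C^1$ to $x+2x_\circ$. So $\omega>0$ on these circles, and hence in $\G$. This means that $J_h>0$ in $\G$. Moreover $\theta_y=\omega_x>0$ on both circles, and $\theta$ increases by $2\pi$ around each. By \eqref{dh}, their images are positively oriented convex Jordan curves.

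Consider the upper half of $\partial R$. The images of its two vertical parts are nearly vertical arcs of positive length $O(\eps\delta)$, standing on the real axis. The image of the top side joins their upper ends. It is nearly horizontal and has length $4\rho\delta$. It is the graph of a concave function, because $\theta_x=-\omega_y\le0$ there. So it lies above the real axis. By symmetry, if $\eps$ is small compared with $\rho$, then $h(\partial R)$ is a positively oriented Jordan curve, made of four $\mathscr C^1$ arcs that meet at nearly right angles.

As $\delta\to0$, the derivatives of $h$ stay bounded on $\G$, and $h$ converges uniformly, up to a constant, to $2e^{iy}\sinh(x+2x_\circ)$. So for small $\delta$ the curve $h(\partial R)$ lies between the two convex curves. The three curves bound a triply connected Lipschitz domain $\Y$. By the argument principle, $h$ is a diffeomorphism of $\G$ onto $\Y$.

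\subsection{Sliding}
Choose $0<\sigma<\delta/2$ so that $\omega=0$ on the parts of $\partial R$ where $|y|\ge\delta-2\sigma$. By \eqref{dh}, $h$ is constant on the four vertical segments among these parts. Extend $h$ to $R\cap\{|y|\ge\delta-2\sigma\}$ by
\[
h(x+iy)=h(x\pm i\delta),\qquad\pm y>0.
\]
The extension is Lipschitz. On the added set $h_y=0$ and $|h_x|=2$, so its Hopf differential is still $\dd z^2$. Now define
\[
\X=\{|x|<x_\circ\}\setminus\{|x|\le\rho\delta,\ |y|\le\delta-\sigma\},\qquad h_s(z)=h(z+is),\quad|s|\le\sigma.
\]
In the $\zeta$-plane, $\X$ is an annulus with an annular sector removed.

Each $h_s$ maps $\overline\X$ onto $\overline\Y$, and its fibers are points or vertical segments. A continuous monotone $\W^{1,2}$-map between the closures of finitely connected Lipschitz domains of the same connectivity is a uniform and strong limit of homeomorphisms \cite[Theorem 1.3]{IOm}. All $h_s$ have the same boundary correspondence, so they belong to one class $\Hb$.

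Their Hopf differential $\dd z^2$ is real along $\partial\X$. Indeed, the boundary consists of horizontal and vertical arcs, and at each corner, of interior angle $3\pi/2$, the lift has a simple zero. By Theorem~\ref{main}, every $h_s$ is energy-minimal.

The sets $h_s^{-1}(\Y)=\G-is$ are distinct, so the maps $h_s$ are distinct. A conformal automorphism relating two of them preserves each of the three boundary components, and is therefore the identity. \qed

\subsection{Open question}
The target in this example has corners, and the construction depends on them. We have not determined all the pairs of domains for which uniqueness fails.

\begin{question}
Is the energy-minimal map in each homotopy class unique when $\Y$ is smoothly bounded and at least triply connected?
\end{question}

\end{document}
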